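\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Det}{\mathrm{Det}}
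\newcommand{\ind}{\mathrm{ind}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\rec}{\mathrm{rec}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\ETNC}{\mathrm{ETNC}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\tu}{\tilde{u}}
\numberwithin{equation}{section}

\title[The ETNC for symmetric Galois groups]{On the equivariant Tamagawa number conjecture for Tate motives and symmetric Galois groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L/K$ be a Galois extension of number fields whose Galois group $G$ is a symmetric group, and suppose that $K$ contains an imaginary quadratic field. We prove the $p$-part of the equivariant Tamagawa number conjecture (ETNC) for $(h^{0}(\mathrm{Spec}(L)),\Z[G])$ at every odd prime $p$ that is prime to the discriminant and the ramification indices of $L/K$. If $L/K$ is unramified and $K$ contains the twelfth roots of unity, we prove the whole conjecture. It follows that every finite group is the Galois group of infinitely many extensions that satisfy the ETNC. No hypothesis is made on $p$-adic regulators, on $\mu$-invariants, or on the splitting of $p$.
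\end{abstract}

\maketitle

\section{Introduction}

The equivariant Tamagawa number conjecture (ETNC) of Burns and Flach \cite{BF1} refines the conjecture of Bloch and Kato on special values of $L$-functions so as to take account of the action of an order on a motive. Its most classical instance is a Galois-equivariant form of the analytic class number formula. Given a finite Galois extension $L/K$ of number fields with group $G$, one compares the leading terms at $s=0$ of the Artin $L$-functions of $L/K$ with the units and the class group of $L$, and obtains an element $T\Omega(L/K)$ of $K_{0}(\Z[G],\R)$. We write $\ETNC(L/K)$ for the assertion that this element is zero, and $\ETNC_{p}(L/K)$ for its $p$-part.

The conjecture is known when $L/\Q$ is abelian \cite{BG,Fl}, and in many cases when $L$ is abelian over an imaginary quadratic field \cite{Bl,BH}. Its minus part is known for abelian CM-extensions \cite{BBDS,DKS}. For non-abelian $G$, the whole conjecture has been established only for special groups. Burns and Flach \cite{BF2} treated a family of quaternion extensions of $\Q$. Johnston and Nickel \cite{JN} treated families of dihedral extensions, and many $p$-parts for Frobenius groups, by showing that the relevant part of $K_{0}(\Z_{p}[G],\Q_{p})$ is detected by an extension for which the conjecture was already known. In \cite{JN2} they obtained results for a much wider class of totally real extensions, subject to Leopoldt's conjecture.

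Symmetric groups are a natural test case. Every character of $S_{n}$ is a virtual permutation character, so the conjecture holds over a maximal order. What remains is a system of congruences between the class numbers of the subfields of $L$, corrected by indices of unit groups. Moreover, the conjecture passes to subgroups, and every finite group embeds in some $S_{n}$. We shall prove the following result (see \S \ref{sec:results}).

\begin{theorem*}
Let $L/K$ be a Galois extension of number fields with group $S_{n}$, where $K$ contains an imaginary quadratic field.
\begin{enumerate}
\item $\ETNC_{p}(L/K)$ holds for every odd prime $p$ that is prime to the discriminant and to all ramification indices of $L/K$.
\item If $L/K$ is unramified and $\Q(\zeta_{12}) \subseteq K$, then $\ETNC(L/K)$ holds.
\end{enumerate}
Consequently, for every finite group $G$ there are infinitely many Galois extensions with group $G$ for which the ETNC at $s=0$ holds at all primes.
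\end{theorem*}

We now outline the proof. Let $F$ be a finite extension of an imaginary quadratic field $k$. Critical Hecke $L$-values of $F$ were interpolated by Colmez and Schneps \cite{CS} in special cases and by Kings and Sprang \cite{KS1,KS2} in general. A $p$-adic limit of such values attaches a number $\theta(\chi)$ to each character $\chi$ of finite order that is unramified above $p$. In \S \ref{sec:EK} we prove a class number formula for $\theta$. It combines the residue formulae of Coates and Wiles \cite{CW} and Colmez \cite{Co} with the tame regulators of Gross \cite{Gr}, and its proof uses the homological method of Dasgupta and Spie{\ss} \cite{DS} and Hirose \cite{Hi}.

Differentiating at auxiliary primes turns $\theta(\chi)$ into a polynomial. The class number formula equates the product of these polynomials over the Galois conjugates of $\chi$ with a product of regulators, and we can make the regulators irreducible. Unique factorisation then gives a formula for each $\chi$ separately (\S \ref{sec:compare}). From this we construct units of Iwasawa algebras, one for each field $F$, which satisfy the Artin formalism. An algebraic result (\S \ref{sec:algebra}) assembles them into a unit of a non-abelian group ring. The last step uses the group logarithm, as in the work of Ritter and Weiss \cite{RW} and Kakde \cite{Ka}, but requires no further congruences between $L$-values. Bounded denominators are harmless throughout, and this is why $p$ need not split in $k$.

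The method has clear limits. It needs critical values, and so does not apply to the base field $\Q$. In particular, it does not settle the part of the conjecture for affine groups left open in \cite{JN}. Nor does it treat primes dividing a ramification index, or give new cases of Stark's conjecture.

\subsection*{Notation and conventions}
We fix a prime $p$, an imaginary quadratic field $k \subset \C$, and an isomorphism $\C \simeq \C_{p}$, which determines a prime $\fp$ of $k$. From \S \ref{sec:ETNC} onwards $F$ is a finite extension of $k$ and $g=[F:k]$. An extension or character is \emph{$p$-unramified} if it is unramified at all primes above $p$. Characters of Galois groups have finite image.

\medskip

\begin{tabular}{ll}
$G_{F}$, $1_{F}$ & the absolute Galois group of $F$ and its trivial character\\
$R_{G}$ & the ring of virtual characters of $G$\\
$\Det(x)$ & the homomorphism $\rho \mapsto \det \rho(x)$ on $R_{G}$\\
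$I(D)$ & the ideal generated by the elements $\sigma-1$ with $\sigma \in D$\\
$\sigma_{v}$, $\N v$ & the arithmetic Frobenius and the norm of a prime $v$\\
$W$ & the integers of the completed maximal unramified extension of $k_{\fp}$
\end{tabular}

\section{$p$-adic group rings}\label{sec:algebra}

\subsection{The group logarithm}
Let $\cO$ be a complete discrete valuation ring with uniformiser $p$, perfect residue field and Frobenius $\mathrm{Fr}$. Let $P$ be a finite $p$-group, and let $f$ be a homomorphism on $R_{P}$ that is Galois-equivariant over $\cO$ and whose values are principal units. Extend $\log f$ linearly to class functions. For a $\Z_{p}$-valued class function $h$ put $(\psi h)(x)=h(x^{p})$ and
\[
\cL_{f}(h)=\log f(h)-p^{-1}\mathrm{Fr}(\log f(\psi h)).
\]
Let $\fa$ be the kernel of $\cO[P] \to \cO[P^{\ab}]$.

\begin{theorem}[Oliver, Taylor, Wall]\label{thm:log}
\hspace*{\fill}
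\begin{enumerate}
\item If $f \in \Det(\cO[P]^{\times})$ then $\cL_{f}$ takes values in $\cO$.
\item The map $f \mapsto \cL_{f}$ is a bijection from $\Det(1+\fa)$ to the set of $\cO$-valued functionals that vanish on functions factoring through $P^{\ab}$.
\item If $P$ is abelian, the units of $p$-power order in $\cO[P]$ lie in $\pm P$.
\end{enumerate}
\end{theorem}

\begin{proof}
See \cite[Chapter 6]{Ta}, and \cite[\S 3]{CPT} for general $\cO$.
\end{proof}

\subsection{Groups with torsion-free abelianisations}
Let $\cG$ be a pro-$p$ group with an open abelian normal subgroup $A$, and put $P=\cG/A$. Assume that
\begin{equation}\label{eq:tf}
H^{\ab} \text{ is torsion-free for every subgroup } H \supseteq A.
\end{equation}
Define $\nu:\cG \to A$ by $\nu(x)=x^{|P|}$.

\begin{lemma}\label{lem:roots}
If $\nu(x)=\nu(y)$ then $x$ and $y$ are conjugate by an element of $A$.
\end{lemma}

\begin{proof}
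Lift a central series of $P$ to $\cG=N_{0} \supset \dots \supset N_{s}=A$. Suppose that $x \equiv y$ modulo $N_{i}$ and put $C=\langle x,N_{i}\rangle$. By \eqref{eq:tf}, $x$ and $y$ have the same image in $C^{\ab}$. If $i<s$ then $C/N_{i+1}$ is abelian, so $x \equiv y$ modulo $N_{i+1}$. If $i=s$, the result follows because the commutator subgroup of $C$ is $(x-1)A$.
\end{proof}

\begin{prop}\label{prop:glue}
Let $\cO_{0} \subseteq \cO$ be an unramified finite extension of $\Z_{p}$. Let $\cO'$ be $\cO$ or, if $p$ is odd, a ramified quadratic extension of $\cO$. Let $f$ be a homomorphism on $R_{\cG}$ such that
\begin{enumerate}
\item for each $H \supseteq A$ there is $x_{H} \in \cO'[[H^{\ab}]]^{\times}$ with $f(\ind_{H}^{\cG}\chi)=\chi(x_{H})$ for all linear characters $\chi$ of $H$;
\item the restriction $f_{P}$ of $f$ to $R_{P}$ is Galois-equivariant over $\cO_{0}$.
\end{enumerate}
Then $f_{P} \in \Det(\cO_{0}[P]^{\times})$.
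\end{prop}

\begin{proof}
The induced characters in (1) generate $R_{\cG}$, so $f$ is equivariant over $\cO'$. Dividing by $\Det(f(1))$, we may assume that $f(1)=1$. If $H$ has index $p$ in $H'$ and $\chi$ is a linear character of $H'$, then
\begin{equation}\label{eq:norm}
\chi(x_{H})=\prod_{\eta}(\chi\eta)(x_{H'}),
\end{equation}
where $\eta$ runs over the characters of $H'/H$. By descending induction, every $x_{H}$ is $1$ modulo the radical. If $\cO' \neq \cO$ we multiply $f$ by its conjugate over $\cO$. This replaces $f_{P}$ by $f_{P}^{2}$, which is harmless as $p$ is odd. So let $\cO'=\cO$.

We first show that $f_{P} \in \Det(\cO[P]^{\times})$. For this we may divide by $\Det$ of a lift of $x_{\cG}$, and so assume that $x_{\cG}=1$. Let $\cL_{H}$ be the functional attached to $f \circ \ind_{H}^{\cG}$. We claim that $\cL_{H}(h) \in \cO$ for every locally constant class function $h:H \to \Z_{p}$, and we use induction on $[H:A]$. By Lemma \ref{lem:roots}, $h=h_{1} \circ \nu$ for some $H$-invariant locally constant function $h_{1}$ on $A$. The average of the $H$-conjugates of $\nu(x)$ is a fixed multiple of the transfer of $x$, so it depends only on the image of $x$ in $H^{\ab}$. Hence, after subtracting from $h$ a function on $H^{\ab}$, to which Theorem \ref{thm:log}(1) applies, we may assume that $h_{1}$ vanishes on $A^{H}$.

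The support of $h_{1}$ is then a disjoint union of sets $\bigsqcup_{y \in H/H_{1}}yU$, where $A \subseteq H_{1} \subsetneq H$ and $U$ is an $H_{1}$-stable compact open set on which $h_{1}$ is constant. If $\nu(x)$ or $\nu(x^{p})$ lies in $U$, then $x$ fixes a point of $U$ and so lies in $H_{1}$. Thus for $h_{U}=1_{U} \circ \nu$ we have $\psi(\ind\, h_{U})=\ind(\psi h_{U})$, whence $\cL_{H}(\ind\, h_{U})=\cL_{H_{1}}(h_{U}) \in \cO$. Since $h$ is a $\Z_{p}$-linear combination of the functions $\ind\, h_{U}$, the claim follows.

Now apply Theorem \ref{thm:log}(2) to all finite quotients of $\cG$. After dividing $f$ by the resulting compatible family of determinants we have $\cL_{f}=0$, and so $\log f=0$. By Theorem \ref{thm:log}(3), $x_{H}=\pm \gamma_{H}$ with $\gamma_{H} \in H^{\ab}$. Suppose that $x_{H'}=1$ and $[H':H]=p$. By \eqref{eq:norm}, $x_{H}=\gamma_{H}$ and $\gamma_{H}$ has trivial image in $(H')^{\ab}$. As $\gamma_{H}$ is $H'$-invariant, the transfer of this image is $\gamma_{H}^{p}$. Hence $\gamma_{H}=1$ by \eqref{eq:tf}, and by induction $f=1$.

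Thus the original $f_{P}$ equals $\Det(y)$ with $y \in \cO[P]^{\times}$. By (2) the image of $y$ in $\cO[P^{\ab}]$ lies in $\cO_{0}[P^{\ab}]$, so we may assume that $y \in 1+\fa$. Then $\cL_{f_{P}}$ takes values in $\cO_{0}$, and we conclude by applying Theorem \ref{thm:log}(2) over both $\cO_{0}$ and $\cO$.
\end{proof}

\section{The ETNC and $p$-adic regulators}\label{sec:ETNC}

\subsection{Preliminaries}\label{subsec:prelim}
We define $T\Omega$ by means of Tate sequences, as in \cite[\S 4]{BrB}; for the equivalence with other formulations see \cite[\S 5]{JN}. Recall that
\[
K_{0}(\Z_{p}[G],\C_{p}) \simeq \Hom(R_{G},\C_{p}^{\times})/\Det(\Z_{p}[G]^{\times}),
\]
and that $T\Omega$ is compatible with passage to subgroups and quotients \cite[Proposition 4.1]{BF1}. Since $\Det(\Z_{p}[G]^{\times})$ is compact, we can choose a single homomorphism
\[
u:R_{G_{k}} \longrightarrow \C_{p}^{\times}
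\]
that represents $T\Omega(M/k)$ for every finite Galois extension $M/k$. For a character $\rho$ of $G_{F}$ put $u(\rho)=u(\ind\,\rho)$. Then $u$ also represents $T\Omega(M/F)$, so $\ETNC_{p}(M/F)$ says that $u$ restricts to an element of $\Det(\Z_{p}[\Gal(M/F)]^{\times})$. The analytic class number formula gives
\begin{equation}\label{eq:acnf}
u(1_{F}) \in \Z_{p}^{\times}.
\end{equation}

\subsection{Auxiliary primes}
We use Taylor--Wiles patching in its ultrafilter form (compare \cite{Sw}). Fix a non-principal ultrafilter on the natural numbers $m$; limits and the words `almost all' refer to it. Bounded sequences in $\C_{p}$ modulo null sequences form a complete algebraically closed field $\C_{p}'$, in which every bounded sequence of $\C_{p}$ has a limit. The limits of sequences in $W$ form a complete discrete valuation ring $W'$ with the same uniformiser. Repeating the construction gives $\C_{p}''$ and $W''$.

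Let $n=n(m)$ tend to infinity. We are free to decrease $n$, provided that it still tends to infinity. An \emph{auxiliary prime} $q$ of $F$ is a sequence of primes with $\N q \equiv 1 \pmod{p^{n}}$, together with homomorphisms $\log_{q}:F_{q}^{\times} \to \Z/p^{n}$ that are surjective on units. A \emph{patched character} $\varphi$ of $F$ is a sequence of homomorphisms $G_{F} \to \Z/p^{n}$ unramified outside a finite set of auxiliary primes. We write $\varphi_{v}$ for its local components, and $\varphi(v) \in \Z_{p}$ for the limit of $\varphi(\sigma_{v})$. We call $\varphi$ a \emph{Dirichlet character of conductor $\ell$} if it is the restriction of a sequence of surjections $(\Z/\ell)^{\times} \to \Z/p^{n}$ with $\ell$ prime.

The next lemma is a form of the argument of Thaine and Rubin \cite{Ru}.

\begin{lemma}\label{lem:cheb}
Let $F \subseteq M \subseteq H$ be number fields with $H/F$ Galois, $H/M$ abelian and $\mu_{p^{n}} \subset H$. Put $w=[M:F]\,|\mu_{p^{\infty}}(M)|$. Let $\Sigma$ be a finite set of primes of $F$ that generates the class group and contains the primes above $p$ and those ramified in $H$. Let $U=\cO_{F,\Sigma}^{\times}$ and $\sigma \in \Gal(H/F(\mu_{p^{n}}))$.
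\begin{enumerate}
\item The maps $\log_{q}|_{U}$, for primes $q$ of degree one with Frobenius $\sigma$, include a coset of $w\Hom(U,\Z/p^{n})$.
\item Given $\varphi_{v}:F_{v}^{\times} \to \Z/p^{n}$ for $v \in \Sigma$, there is a global character with components $w\varphi_{v}$ that is unramified outside $\Sigma$ and two primes with Frobenius $\sigma$.
\item Let $F=M$, let $r \in \Hom(U,\Z/p^{n})$, and let $y \in \prod_{v \in \Sigma}\cO_{v}^{\times}$ have trivial Artin symbol on $H$. There is a principal prime $q=(\pi)$ of degree one, split in $H$, such that $\log_{q}|_{U}=wr$ and $\pi/y^{w}$ is a $p^{n}$-th power at $\Sigma$.
\item Let $F=M$, with $p$ odd or $\sqrt{-1} \in F$. Let $\psi:G_{F} \to \Z/p^{a}$ be ramified only at primes of norm $1$ modulo $p^{n}$, where $p^{a}w \mid p^{n}$. Then $\psi$ lifts to a character with values in $\Z/(p^{n}/w)$ that is ramified at no more than one further prime $q$, of norm $1$ modulo $p^{n}$. The Frobenius of $q$ can be varied in a coset of $\Gal(H/F(\mu_{p^{n}}))^{w}$.
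\end{enumerate}
\end{lemma}

\begin{proof}
If $x \in U$ is a $p^{n}$-th power in $H$, then $x^{w}$ is a $p^{n}$-th power in $F$. This follows from Schinzel's theorem on abelian binomials \cite{Sc} on taking norms from $M$. Kummer theory and Chebotarev's theorem now give (1). They also show that the coset may be taken to contain $0$ if $\sigma$ is a $w$-th power in $\Gal(H/F(\mu_{p^{n}}))$. For (2), choose $q,q'$ so that $w\sum\varphi_{v}+\log_{q}-\log_{q'}$ vanishes on $U$. For (3), enlarge $H$ by the ray class field of a large modulus supported on $\Sigma$, and take $\sigma$ to be the Artin symbol of $y^{-w}$.

For (4), enlarge $\Sigma$ to contain the primes ramified in $\psi$. Lift the components of $\psi$ at $\Sigma$ to $\varphi_{v}:F_{v}^{\times} \to \Z/p^{n}$, unramified where $\psi$ is. Modulo $p^{n}/w$, the restriction of $\sum \varphi_{v}$ to $U$ kills torsion and so has the form $p^{a}r$. By our hypothesis $U/U^{p^{n}}$ injects into $F(\mu_{p^{n}})^{\times}/p^{n}$, so there is a prime $q$ with $\log_{q}=-r$. Then $\sum\varphi_{v}+p^{a}\log_{q}$ defines the lift. The last assertion follows from the first sentence of the proof.
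\end{proof}

\subsection{Regulators}\label{subsec:reg}
Let $M/F$ be Galois with group $G$, and let $Q$ be a finite set of auxiliary primes split in $M$. For $q \in Q$ let $t_{q}$ be an indeterminate and put $\phi_{q}=\log_{q}+t_{q}\ord_{q}$. Let $Y$ be the free $\C_{p}[t]$-module on the places of $M$ above $\infty$ and $Q$. Each archimedean place $w$ is induced by a unique $k$-embedding $\tau_{w}:M \to \C \simeq \C_{p}$. For a $Q$-unit $\epsilon$ of $M$ put
\[
\lambda_{\infty}(\epsilon)=-\sum_{w}\log|\epsilon|_{w}\, w, \qquad
\lambda_{Q}(\epsilon)=\sum_{w \mid \infty}\log_{p}(\tau_{w}\epsilon)\,w+\sum_{q \in Q}\sum_{w \mid q}\phi_{q}(\epsilon_{w})\,w.
\]
Here we lift $\log_{q}$ to $\Z_{p}$; the resulting error disappears in the limit. For a representation $\rho$ of $G$ put $E(\rho)=\prod_{v \mid \fp}\det(1-\sigma_{v}/\N v \mid \rho^{I_{v}})$. If $\rho$ has no trivial constituent, define
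\[
z_{Q}(\rho)=\lim\, u(\rho)^{-1}E(\rho)L_{Q}^{*}(\check{\rho},0)\det(\lambda_{Q}\circ\lambda_{\infty}^{-1} \mid \Hom_{G}(\rho,Y)) \in \C_{p}'[t].
\]
Like Stark's regulator, $z_{Q}(\rho)$ is multiplicative in $\rho$ and invariant under inflation and induction. Whenever we pass to an extension of $F$, it is understood that $Q$ is replaced by the set of primes above it, and that the variables for all primes above $q$ are set equal to $t_{q}$.

Now let $M/F$ be abelian and $p$-unramified. Let $S$ be a non-empty finite set of primes not dividing $p$, disjoint from $Q$ and containing the ramified primes. We allow $S$ to contain auxiliary primes. Let $\epsilon_{S,Q}$ be the Rubin--Stark element of rank $g+|Q|$ for the set $S \cup Q \cup \{v \mid \infty\}$ and the split places $Q \cup \{v \mid \infty\}$. Regard $u$ and $E$ as elements of $\C_{p}[G]$. Write $\lambda_{1},\dots,\lambda_{g}$ and $\phi_{q}$ for the $\C_{p}[G][t]$-valued coordinates of $\lambda_{Q}$, and put
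\[
z_{S,Q}=\lim\, E \cdot \Big(\bigwedge_{i}\lambda_{i}\wedge\bigwedge_{q}\phi_{q}\Big)(u^{-1}\epsilon_{S,Q}).
\]
For $\chi \neq 1$, $\chi(z_{S,Q})$ is $z_{Q}(\chi)$ times the Euler factors $1-\chi(\sigma_{v})^{-1}$ at those $v \in S$ where $\chi$ is unramified. We omit $Q$ when it is empty.

Finally, let $\varphi:G_{F} \to \Z/p^{n}$ be unramified outside $S$ and split at $Q$, and fix $v_{0} \in S$. Up to a sign fixed by ordering the places and the fundamental units, $\zeta_{F,S \cup Q}^{*}(0)$ is $h_{S \cup Q}/w_{F}$ times a determinant with one row for each place in $S \cup Q \cup \{v \mid \infty\}$ other than $v_{0}$. We define $\Reg_{S,Q}(\varphi)$ by replacing these rows by the $\lambda_{i}$, the $\phi_{q}$, and the $\varphi_{v}$ for $v \in S \setminus \{v_{0}\}$. In the group ring of $\Z/p^{n}$ we write $1+T$ for the standard generator.

\begin{prop}\label{prop:z}
There is $\alpha \in \C_{p}^{\times}$, depending only on $F$, with the following properties.
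\begin{enumerate}
\item The element $z_{S,Q}$ lies in $\alpha W'[G][t]$. It has degree at most one in $t_{q}$, and the coefficient of $t_{q}$ is $z_{S,Q \setminus \{q\}}$. Adding an unramified prime $v$ to $S$ multiplies it by $1-\sigma_{v}^{-1}$.
\item Let $\varphi$ be a patched character unramified outside $S \cup Q$. Let $z_{S \cup Q}(\varphi;T) \in \alpha W'[G][[T]]$ be the limit of the elements $z_{S \cup Q}$ in the group rings of $G \times \Z/p^{n}$. Then
\[
z_{S \cup Q}(\varphi;T) \equiv z_{S,Q}(\varphi)\,T^{|Q|} \pmod{T^{|Q|+1}},
\]
where $z_{S,Q}(\varphi)$ is obtained by substituting $\varphi_{q}$ for $\phi_{q}$ multilinearly.
\item If $M/F$ is cut out by $\varphi:G_{F} \to \Z/p^{n}$, then
\[
u(1_{F})\,z_{S,Q} \equiv E(1_{F})\Reg_{S,Q}(\varphi)\,T^{|S|-1} \pmod{\alpha T^{|S|}}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
As $M/F$ is $p$-unramified, $|\mu_{p^{\infty}}(M)|$ and the denominators of the $\lambda_{i}$ are bounded in terms of $F$. So there is a prime $\fc$ of large residue characteristic, split in $M$, such that $\N\fc-1$ has bounded valuation. Modifying $L$-functions at $\fc$ multiplies $\epsilon_{S,Q}$ by $1-\N\fc$.

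By the definition of $u$, the product of $u^{-1}$ with the $\fc$-modified zeta element of Burns, Kurihara and Sano is a $\Z_{p}[G]$-basis of the determinant of their Weil-\'etale complex. The proofs of \cite[Theorems 1.1 and 1.5]{BKS} use only that the zeta element is a basis, and so apply to this product. They give two statements about the elements $\eta_{Q}=(1-\N\fc)u^{-1}\epsilon_{S,Q}$. First, with $r=g+|Q|$,
\begin{equation}\label{eq:BKS}
\Big\{\Phi(\eta_{Q}) : \Phi \in \bigwedge\nolimits^{r}\Hom_{G}(U^{\fc},\Z_{p}[G])\Big\}=\mathrm{Fit}^{r}(\mathrm{Sel}).
\end{equation}
Here $U^{\fc}$ is the group of $(S \cup Q)$-units of $M$ that are $1$ modulo $\fc$. The module $\mathrm{Sel}$ is an extension of $X_{S} \oplus \Z_{p}[G]^{r}$ by the $p$-part of the $(S \cup Q)$-ray class group modulo $\fc$, and $X_{S}$ is the kernel of the augmentation $\bigoplus_{v \in S}\Z_{p}[G/G_{v}] \to \Z_{p}$. Second, the $\eta_{Q}$ satisfy the congruences of Mazur, Rubin and Sano. These express the leading term of a Rubin--Stark element, at places that split in a subextension, through the local reciprocity maps at those places. Applying the $\lambda_{i}$ and $\phi_{q}$ to them gives (2) and (3).

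By \eqref{eq:BKS}, the denominators of $z_{S,Q}$ are bounded. An element of the inertia group of $k_{\fp}$ multiplies $\bigwedge\lambda_{i}$ by a sign that does not depend on $M$, and by its transfer to $G$. The latter is trivial as $M/F$ is $p$-unramified. This gives $\alpha$, and the rest of (1) is immediate from the definitions.
\end{proof}

\subsection{Varying the auxiliary primes}
Up to a non-zero constant, $z_{Q}(\rho)$ is the determinant of the matrix $A$ of $\lambda_{Q}$ on the $\rho$-part. Here we use a basis made from units and from generators of a fixed power of the primes above $Q$. Adding a prime $q$ that has a principal prime factor $(\pi)$ in $M$ replaces $A$ by
\begin{equation}\label{eq:border}
\begin{pmatrix} A & C \\ R & B+t_{q} \end{pmatrix},
\end{equation}
where $R$ records $\log_{q}$ on the $Q$-units and $C$ records $\lambda_{Q}(\pi)$. We have no control over $B$. However, we can apply Lemma \ref{lem:cheb}(3) to $M$ with any $y$ whose $p$-component has norm one to $\Q_{p}$. This norm condition does not restrict the $\C_{p}$-span of the vectors $(\log_{p}\tau_{w}y)_{w}$, since only half of the embeddings of $M$ occur. Hence the possible families $(R,C)$, taken for all irreducible $\rho$ simultaneously, are Zariski dense in the space of all such families.

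\begin{lemma}\label{lem:generic}
Let $M/F$ be Galois and let $Q$ be split in $M$.
\begin{enumerate}
\item After enlarging $Q$, we have $z_{Q}(\rho) \neq 0$ for all irreducible $\rho \neq 1$. Moreover, the $z_{Q}(\chi)$ for linear $\chi \neq 1$ are irreducible, are pairwise non-proportional, and all involve a common variable.
\item Let $\varphi$ be a Dirichlet character of conductor $\ell$ that is split at $Q$. After enlarging $Q$ by further primes split in $\varphi$, the polynomial $\Reg_{S,Q}(\varphi)$ for the field $M$ and $S=\{w \mid \ell\}$ has non-zero limit.
\end{enumerate}
\end{lemma}

\begin{proof}
If $A$ is singular, then for generic $(R,C)$ the map $\ker A \to \mathrm{coker}\, A$ induced by $CR$ is non-zero. Expanding $A-C(B+t_{q})^{-1}R$ in powers of $t_{q}^{-1}$ shows that \eqref{eq:border} then has smaller corank than $A$. So we can make all $z_{Q}(\rho)$ non-zero and, by adding a further prime, non-constant.

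For linear $\chi$ the determinant of \eqref{eq:border} is $(B+t_{q})\det A-R\,\mathrm{adj}(A)\,C$. As $\det A$ has degree at most one in each variable, it is squarefree, so none of its factors divides $\mathrm{adj}(A)$. For generic $(R,C)$ the new determinant is therefore irreducible. If two of these determinants were proportional, the corresponding rational functions $RA^{-1}C$ would differ by a constant, which is false generically. This proves (1).

The proof of (2) is the first paragraph again, with extra rows $\varphi_{w}$ for $w \mid \ell$. The condition that $q$ split in $\varphi$ says only that the entries $\varphi_{w}(\pi)$ have sum zero, and one of these rows is omitted.
\end{proof}

\begin{lemma}\label{lem:fitting}
Let $M/F$ be abelian and $p$-unramified. Let $J$ be the $\cO_{\C_{p}'}[G]$-module generated by the coefficients of $z_{S,Q}$ for all $Q$. Then
\[
J \supseteq p^{c}\prod_{v \in S}I(G_{v})^{c}.
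\]
The constant $c$ depends only on $|S|$, the number of generators of $G$, and the maximal subextension $M_{0}/F$ of degree prime to $p$.
\end{lemma}

\begin{proof}
Here `bounded' means bounded in terms of these data. The coinvariants of $\mathrm{Sel}$ under $\Gal(M/M_{0})$ form the corresponding module for $M_{0}$. So for $Q=\emptyset$ the module $\mathrm{Sel}$ has boundedly many generators. The same is then true of the ray class group, since $X_{S}$ has a presentation of bounded size. The primes split in $M(\mu_{p^{n}})$ generate a subgroup of bounded index in this class group. Hence there is a set $Q$ of bounded size for which \eqref{eq:BKS} contains $p^{c}\prod I(G_{v})^{c}$. It remains to show that $J$ contains a bounded multiple of $(f_{1}\wedge\dots\wedge f_{r})(\eta_{Q})$ for all $\Z_{p}[G]$-valued functionals $f_{j}$. We may assume that these are defined on all $(S \cup Q)$-units.

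Let $\beta$ be a normal basis generator of $\cO_{M} \otimes \Z_{p}$ over $\cO_{F} \otimes \Z_{p}$ of trace $1$. Choose $e_{1},\dots,e_{g} \in p^{2}\cO_{F} \otimes \Z_{p}$ of trace zero to $\Q_{p}$ that form a $k_{\fp}$-basis of $F \otimes_{k} k_{\fp}$. For $y_{j}=\exp(e_{j}\beta)$, the determinant of $(\lambda_{i}(y_{j}))$ is a non-zero constant depending only on $F$ times a unit.

Now add primes $q_{1},\dots,q_{r}$, with generators $\pi_{j}$, one at a time. By Lemma \ref{lem:cheb}(3) we can arrange the following in the limit.
\begin{itemize}
\item On the $(S \cup Q)$-units, $\phi_{q_{j}}=wf_{j}$.
\item For $j \leq g$, $\lambda_{Q}(\pi_{j})$ has coordinates $w\lambda_{i}(y_{j})$ at infinity and $0$ at $Q$. For $j>g$, it is $w$ times the $j$-th basis vector.
\item For $i \neq j$, $\phi_{q_{j}}(\pi_{i})=0$.
\end{itemize}
We may also substitute an element of the group ring for $t_{q_{j}}$ so that $\phi_{q_{j}}(\pi_{j})=0$. The new Rubin--Stark element is $\epsilon_{S,Q}\wedge\pi_{1}\wedge\dots\wedge\pi_{r}$, so the resulting element of $J$ is
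\[
\pm w^{2r}E\det(\lambda_{i}(y_{j}))\,(f_{1}\wedge\dots\wedge f_{r})(u^{-1}\epsilon_{S,Q}).
\]
As $E$ is a unit divided by a fixed power of $p$, the lemma follows.
\end{proof}

\section{A $p$-adic class number formula}\label{sec:EK}

Let $j$ tend to infinity through the factorials. For an ideal $\fb$ of $F$, the ideal $(\N_{F/k}\fb)^{j}$ has a canonical generator $\langle\fb\rangle^{j}$ once $h_{k}w_{k}$ divides $j$. Let $\delta$ be the $p$-adic valuation at $\fp$ of the discriminant of $F/k$.

\begin{theorem}\label{thm:theta}
There are constants $c_{j} \in \C_{p}^{\times}$, depending only on $k$ and $\fp$, such that for $M/F$ abelian and $p$-unramified, and $S$ as in \S \ref{subsec:reg}, the limit
\begin{equation}\label{eq:theta}
\theta_{S}=\lim_{j}\, c_{j}^{g}\,p^{j\delta}\sum_{(\fb,S)=1}\langle\fb\rangle^{-j}\sigma_{\fb}^{-1} \in \C_{p}[G]
\end{equation}
exists, the sum being taken in $\C[G]$. There are elements $\theta_{S,Q}$, with $\theta_{S,\emptyset}=\theta_{S}$, that satisfy parts (1) and (2) of Proposition \ref{prop:z} for a possibly different $\alpha$. In the situation of part (3) we have
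\begin{equation}\label{eq:cnf}
\theta_{S,Q} \equiv E(1_{F})\Reg_{S,Q}(\varphi)\,T^{|S|-1} \pmod{\alpha T^{|S|}}.
\end{equation}
\end{theorem}

The proof occupies this section. We shall carry along non-zero constants that depend only on $g$, and determine them in \S \ref{subsec:elliptic}.

\subsection{The Eisenstein--Kronecker class}
We need an adelic form of the class constructed by Kings and Sprang \cite{KS1}. Let $\mathcal{E}/W$ be an elliptic curve with complex multiplication by $\cO_{k}$, and fix an invariant differential over $\overline{\Q}$ with period lattice $\Omega_{\infty}\cO_{k}$. Fix a prime $\fc \nmid 6p$ of $F$, and let $\Gamma \subset F^{\times}$ be the group of elements prime to $p\fc$. For fractional ideals $\fa$ prime to $p\fc$, the abelian schemes $A_{\fa}=\mathcal{E} \otimes_{\cO_{k}} \fa$ form an inverse system with \'etale transition maps, on which $\Gamma$ acts. They share their henselisation at the closed point of the zero section; let $\Omega$ be its module of $g$-forms. The $k$-embeddings $\tau_{1},\dots,\tau_{g}$ of $F$ give coordinates $z_{1},\dots,z_{g}$ on the Lie algebra. Put $dz=dz_{1}\wedge\dots\wedge dz_{g}$ and $\partial=\prod_{i}\partial/\partial z_{i}$.

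Let $\cK$ be the inverse limit of the Cousin complexes of $\Omega^{g}_{A_{\fa}/W}$ under the trace maps, which are surjective. Then $H^{i}(\cK)=\varprojlim H^{i}(A_{\fa},\Omega^{g})$. The cycle $D=\N\fc\,[0]-[A_{\fa}[\fc]]$ defines a $\Gamma$-invariant cocycle in $\cK^{g}$. Its class in $H^{g}(\cK)=W$ is its degree, which is zero. Let $b \in \{2,3\}$ be different from $p$. The trace along $b \in \Gamma$ acts on $H^{i}(\cK)$ as $b^{g-i}$. Hence $\kappa=\prod_{i=1}^{g}(b^{i}-1)$ annihilates the $\Gamma$-cohomology of $\tau_{<g}\cK$. So $\kappa D$ is the boundary of a cochain $\mathcal{B}$ in the total complex $C^{\bullet}(\Gamma,\cK)$.

Let $\cS$ be the group of locally constant, compactly supported, $\Z$-valued functions on the finite adeles of $F$ away from $p\fc$. Let $\cS_{0}$ be the kernel of evaluation at $0$. For small $\fa$, an element $\xi \in \cS$ is a linear combination of torsion sections of $A_{\fa}$. The corresponding combination of translations maps $\cK$ to the Cousin resolution of $\Omega$, independently of $\fa$, and sends $D$ to $\xi(0)(\N\fc-1)[0]$. Thus $\mathcal{B}$ gives a class
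\begin{equation}\label{eq:residue}
\Eis \in H^{g-1}(\Gamma,\Hom(\cS_{0},\Omega)) \quad \text{with coboundary} \quad \kappa(\N\fc-1)\,e \in H^{g}(\Gamma,\Omega).
\end{equation}
Here the coboundary comes from $0 \to \cS_{0} \to \cS \to \Z \to 0$, and $e$ is the equivariant class of the zero section.

\begin{lemma}\label{lem:complex}
Let $\Delta \subset \cO_{F}^{\times}$ be torsion-free of finite index, with fundamental class $[\Delta]$ oriented by the functions $\log|\tau_{i}|$. Let $\xi \in \cS_{0}^{\Delta}$, and let $f\,dz$ represent $\langle\Eis,[\Delta]\otimes\xi\rangle$. For large $j$,
\[
\partial^{j-1}f(0)=c(g)\,\kappa\,(j-1)!^{g}\,\Omega_{\infty}^{-gj}\sum_{x \in F^{\times}/\Delta}\tilde{\xi}(x)\N_{F/k}(x)^{-j},
\]
where $\tilde{\xi}=\xi \otimes 1_{\cO_{F}\otimes\Z_{p}} \otimes (\N\fc\,1_{\cO_{\fc}}-1_{\fc^{-1}\cO_{\fc}})$ and $c(g) \neq 0$ depends only on $g$.
\end{lemma}

\begin{proof}
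This is the absolutely convergent case of the computation in \cite[\S 3]{KS1}. We give a direct argument. Let $X=\R_{>0}^{g}/\R_{>0}$, and on $(\C^{g} \setminus \{0\}) \times X$ put $s_{i}=r_{i}\bar{z}_{i}/\sum_{l} r_{l}|z_{l}|^{2}$. The Cauchy--Fantappi\`e form
\[
\omega=\sum_{i}(-1)^{i}s_{i}\,ds_{1}\wedge\dots\wedge\widehat{ds_{i}}\wedge\dots\wedge ds_{g}\wedge dz
\]
is $(\C^{\times})^{g}$-invariant and closed under $\bar{\partial}+d_{X}$, and its residue at $0$ is a non-zero constant. If all $z_{i}$ are non-zero, then $(s_{i}z_{i})_{i}$ parametrises the standard simplex. So $\int_{X}\omega$ is a non-zero constant times $dz/z_{1}\cdots z_{g}$.

The sum of the translates of $\partial^{2}\omega$, weighted by $\kappa D$, converges absolutely. Up to a constant, it defines a class in $H^{g-1}(A_{\fa}(\C) \setminus A_{\fa}[\fc],\Delta;\Omega^{g})$ with the same residue as $\partial^{2}\mathcal{B}$. The difference of the two classes comes from $H^{g-1}(A_{\fa}(\C),\Delta;\Omega^{g})$. On this group $\partial$ is nilpotent, since it annihilates each $H^{i}(A_{\fa}(\C),\Omega^{g})$. Now apply $\partial^{j-3}$, evaluate on $\xi$, and unfold the integral over $X/\Delta$.
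\end{proof}

\subsection{A $p$-adic functional}
As in \cite{KS2}, we treat non-ordinary primes by $p$-adic Fourier theory. Let $\mathbb{D}$ be the generic fibre over $\C_{p}$ of the formal group of $A_{\fa}$, which is a product of Lubin--Tate groups. The logarithm makes the $z_{i}$ into functions on $\mathbb{D}$. Let $\mathfrak{Y} \subset F \otimes_{k} k_{\fp}$ be the inverse different, $\mathfrak{Y}^{\times}$ its set of generators, and $y_{i}=\tau_{i}(y)$.

By the theorem of Schneider and Teitelbaum \cite[Theorems 2.3 and 3.6]{ST}, $\mathbb{D}$ is the space of locally $k_{\fp}$-analytic characters of $\mathfrak{Y}$, and the Fourier transform identifies $f \in \cO(\mathbb{D})$ with a locally $k_{\fp}$-analytic distribution $\mu_{f}$ on $\mathfrak{Y}$. Near the origin the pairing is $\exp(\Omega_{p}\sum y_{i}z_{i})$, for a period $\Omega_{p}$ of $\mathcal{E}$. Define
\[
\cI(f\,dz)=\Omega_{p}^{-g}\int_{\mathfrak{Y}^{\times}}(y_{1}\cdots y_{g})^{-1}d\mu_{f}.
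\]
This functional is continuous and $\Gamma$-invariant. The functions $p^{j\delta}(y_{1}\cdots y_{g})^{j-1}$ converge, as locally analytic functions, to the integrand extended by zero. Hence
\begin{equation}\label{eq:limit}
\cI(f\,dz)=\lim_{j}\,\Omega_{p}^{-gj}p^{j\delta}\,\partial^{j-1}f(0).
\end{equation}
On $\Omega$, the functional $\cI$ is bounded, and it is a limit of scalar multiples of $W[1/p]$-valued functionals. So $\cI(\Omega) \subseteq \alpha W$ for some $\alpha$ depending only on $F$.

\begin{lemma}\label{lem:euler}
We have $\cI(e)=\pm E(1_{F})\log_{p}\tau_{1}\cup\dots\cup\log_{p}\tau_{g}$ in $H^{g}(\Gamma,\C_{p})$, with a sign depending only on $g$.
\end{lemma}

\begin{proof}
The common zeros of the $z_{i}$ are the torsion points of $\mathbb{D}$, and they are reduced. The Koszul complex of $z_{1},\dots,z_{g}$ is thus an equivariant resolution of the functions on the torsion points, with last term $\cO(\mathbb{D})\,dz$. The class $e$ is the image of the characteristic function of the origin under the iterated connecting map.

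Multiplication by $z_{i}$ is the transpose of $\Omega_{p}^{-1}\partial/\partial y_{i}$. So the Koszul complex is dual to the de Rham complex of locally analytic functions on $\mathfrak{Y}$, and the characteristic function of the origin corresponds to the Haar distribution of mass one. The functional $\cI$ corresponds to the invariant form $1_{\mathfrak{Y}^{\times}}\,d\log y_{1}\wedge\dots\wedge d\log y_{g}$. In the double complex of $\Gamma$-cochains with values in forms on $\mathfrak{Y}^{\times}$, the function $\log_{p}y_{i}$ is a homotopy between $d\log y_{i}$ and the cocycle $\pm\log_{p}\tau_{i}$. The invariant form is therefore cohomologous to $\pm 1_{\mathfrak{Y}^{\times}}\bigcup_{i}\log_{p}\tau_{i}$. Finally, $\mathfrak{Y}^{\times}$ has measure $\prod_{v \mid \fp}(1-1/\N v)=E(1_{F})$.
\end{proof}

\subsection{Cycles}\label{subsec:cycles}
Choose a finite set $\Sigma \supseteq S \cup Q$, prime to $p\fc$, that generates the class group. Let $\Gamma_{\Sigma}$ be a complement to the roots of unity in $\cO_{F,\Sigma}^{\times}$, oriented by its regulator. Let $a \in F_{v}^{\times}$ act on functions with values in the group ring by $(af)(x)=\rec_{v}(a)f(x/a)$. On $F_{v}^{\times}$ define
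\[
f_{v}=\rec_{v}\cdot 1_{\cO_{v}} \ \ (v \in S), \qquad f_{v}=\phi_{v}\cdot 1_{\cO_{v}} \ \ (v \in Q),
\]
and put $f_{v}=f_{v}^{0}=\sum_{i \geq 0}\pi_{v}^{i}1_{\cO_{v}}$ for the other $v \in \Sigma$. The cocycle $a \mapsto (1-a)f_{v}$ takes values in locally constant functions of compact support on $F_{v}$, which vanish near $0$ if $v \in S$. Let $\mathbf{c}_{v}$ be its class, and put
\[
\vartheta_{S,Q}=[\Gamma_{\Sigma}]\cap\bigcup_{v \in \Sigma}\mathbf{c}_{v} \in H_{g-1}(\Gamma_{\Sigma},\cS_{0}\otimes \mathcal{R}).
\]
Here $\mathcal{R}=\Z[G]$ if $Q$ is empty and $\mathcal{R}=\Z/p^{n}[G][t]$ otherwise. We use the function $1_{\cO_{v}}$ outside $\Sigma$, and the fact that $\prod_{v \in \Sigma}\rec_{v}$ is trivial on $\Gamma_{\Sigma}$. Define $\theta_{S,Q}$ by
\begin{equation}\label{eq:def}
c(g)\,\kappa\,w_{F}\,(\N\fc-\sigma_{\fc})\,\theta_{S,Q}=\lim\,\cI\langle\Eis,\vartheta_{S,Q}\rangle .
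\end{equation}
By Shapiro's lemma this does not depend on $\Sigma$.

Let $Q$ be empty, and let $\mathcal{U}$ be a small open subgroup of $\prod_{v \in S}\cO_{v}^{\times}$. Shapiro's lemma also identifies $\vartheta_{S,\emptyset}$ with a sum of cycles $\rec(x)[\Delta]\otimes\xi_{x}$. Here $x$ runs over idelic representatives of the ray class group of level $\mathcal{U}$, each class being counted $w_{F}$ times, and $\xi_{x}$ is the characteristic function of $x(\mathcal{U}\times\prod_{v \notin S}\cO_{v})$. The sum in Lemma \ref{lem:complex} for $\xi_{x}$ is a smoothed partial $L$-series times the $j$-th power of a $p$-adic unit, and this power tends to $1$. So \eqref{eq:limit} gives \eqref{eq:theta}, with $c_{j}=(j-1)!(\Omega_{\infty}\Omega_{p})^{-j}$.

For general $Q$ we take $\fc$ as in the proof of Proposition \ref{prop:z}, so that the denominators in \eqref{eq:def} are bounded. If $v \in S$ is unramified, then $f_{v}=(1-\sigma_{v}^{-1})f_{v}^{0}+\sigma_{v}^{-1}1_{\cO_{v}}$. If $v \in Q$, then $\ord_{v}\cdot 1_{\cO_{v}}=f_{v}^{0}-1_{\cO_{v}}$. Since multiples of $1_{\cO_{v}}$ give coboundaries, this proves (1).

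Now suppose that $\rec_{v}=(1+T)^{\varphi_{v}}$ at some prime $v$. As long as one other factor of the cup product vanishes near $0$, we may replace $f_{v}$ by $f_{v}-1_{\cO_{v}}$, which is congruent to $T\varphi_{v}\cdot 1_{\cO_{v}}$ modulo $T^{2}$. Doing this at all $q \in Q$ proves (2).

For \eqref{eq:cnf}, do it at all $v \in S \setminus \{v_{0}\}$. The cocycle attached to $\varphi_{v}\cdot 1_{\cO_{v}}$ has value $\varphi_{v}$ at $0$. Modulo $T$, the class $\mathbf{c}_{v_{0}}$ is the coboundary of $\pm 1$ for $0 \to C_{c}^{\infty}(F_{v_{0}}^{\times}) \to C_{c}^{\infty}(F_{v_{0}}) \to \Z \to 0$. Hence, modulo $T^{|S|}$, the cycle $\vartheta_{S,Q}$ is $\pm T^{|S|-1}$ times the boundary of
\[
[\Gamma_{\Sigma}]\cap\Big(\bigcup_{v \in S \setminus \{v_{0}\}}\varphi_{v}\cup\bigcup_{q \in Q}\phi_{q}\cup\bigcup_{v \in \Sigma \setminus (S \cup Q)}\ord_{v}\Big).
\]
By \eqref{eq:residue} and Lemma \ref{lem:euler}, this gives \eqref{eq:cnf} up to a constant factor. The factor depends only on $g$ and $|\Sigma|$. Since neither side depends on $\Sigma$, it depends only on $g$. Call it $c'(g)$.

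\subsection{Elliptic units}\label{subsec:elliptic}
Let $F=k$. We may then take $\mathcal{B}=\kappa\, d\log\Theta$, where $\Theta$ is the norm-compatible function with divisor $D$. We have $\cI(df)=f(0)-\N\fp^{-1}\sum_{x \in \mathcal{E}[\fp]}f(x)$. The distribution relation for $\Theta$ and Kronecker's limit formula (see \cite[\S 15]{Kat}) therefore show that $\theta_{S}$ is a fixed non-zero multiple of $E\lambda_{1}(\epsilon_{S})$. We multiply all $c_{j}$ by one constant, and rescale all $\theta_{S,Q}$ accordingly, so that
\begin{equation}\label{eq:klf}
\theta_{S}=E\,\lambda_{1}(\epsilon_{S}) \qquad (F=k).
\end{equation}

By class field theory there is a cyclic extension $F/k$ of degree $g$ that is totally ramified at one prime $v \nmid p$ and unramified elsewhere. Let $S=\{v\}$. By \eqref{eq:theta}, the element $\theta_{S}$ for $F/F$ is the product of the values of \eqref{eq:klf} at the characters of $\Gal(F/k)$. This product is $E(1_{F})\Reg_{S}$, and it is non-zero by the theorem of Baker and Brumer \cite{Br}. So $c'(g)=1$, which completes the proof of Theorem \ref{thm:theta}.

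\section{Comparison of analytic and algebraic elements}\label{sec:compare}

\subsection{Regular characters}
We call a linear character $\chi$ of $G_{F}$ \emph{regular} if it is $p$-unramified and non-trivial on $G_{F(\mu_{p^{\infty}})}$. For such $\chi$ choose $S$ so that $\chi$ is locally non-trivial at each $v \in S$. Let $\theta_{Q}(\chi)$ be $\chi(\theta_{S,Q})$ divided by the Euler factors at $S$.

By Lemma \ref{lem:cheb}(2), if we add finitely many auxiliary primes with $\chi(\sigma_{v}) \neq 1$ to $S$, then the components at $Q$ of the patched characters unramified outside $S \cup Q$ become Zariski dense. So $\theta_{Q}(\chi)$ is determined by \eqref{eq:theta} and property (2). In particular, it does not depend on $\fc$ or $\mathcal{B}$.

\begin{lemma}\label{lem:artin}
Let $\chi_{i}$ be $p$-unramified linear characters of extensions $F_{i}$ of $F$ such that $\sum n_{i}\,\ind\,\chi_{i}=0$. Suppose that some $\sigma \in G_{F(\mu_{p^{\infty}})}$ does not have eigenvalue $1$ in any $\ind\,\chi_{i}$. Then $\prod_{n_{i}>0}\theta_{Q}(\chi_{i})^{n_{i}}=\prod_{n_{i}<0}\theta_{Q}(\chi_{i})^{-n_{i}}$.
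\end{lemma}

\begin{proof}
The limits \eqref{eq:theta} satisfy the Artin formalism. Indeed, the $L$-series do, and so do $g$ and $\delta$, the latter by the conductor-discriminant formula. Apply this to the twists of the relation by a patched character of $F$ that is ramified only at $Q$ and at primes with Frobenius $\sigma$. Compare the lowest powers of $T$, and cancel the non-zero Euler factors at the latter primes. The result follows by the density noted above.
\end{proof}

\begin{prop}\label{prop:norm}
If $\chi$ is regular, then $\prod_{\chi'}\theta_{Q}(\chi')=\prod_{\chi'}u(\chi')z_{Q}(\chi')$, where $\chi'$ runs over the conjugates of $\chi$ over $\Q$.
\end{prop}

\begin{proof}
Let $M/F$ be cut out by $\chi$. By taking coefficients, we are free to enlarge $Q$. Lemma \ref{lem:cheb}, applied to the Galois closure of $M/\Q$, gives a Dirichlet character $\varphi_{0}$ whose conductor $\ell$ is split in $M$, such that $\varphi_{0}$ is split at $Q$ and $\varphi_{0}(v) \neq 0$ for $v \in S$. Enlarge $Q$ as in Lemma \ref{lem:generic}(2), and put $\tilde{Q}=Q \cup \{v \mid \ell\}$. By Lemma \ref{lem:cheb}(2) there is a finitely generated $\Z_{p}$-module $\mathcal{X} \ni \varphi_{0}$ of patched characters whose components at $\tilde{Q}$ are Zariski dense. We may take them to be unramified outside $\tilde{Q} \cup V$, where $\chi(\sigma_{v}) \neq 1$ and $\varphi_{0}(v) \neq 0$ for $v \in V$.

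Put $\tilde{S}=S \cup V \cup \tilde{Q}$. The regulator $\Reg_{\tilde{S}}(\varphi)$ of $M$ is a polynomial function on $\mathcal{X}$. It is not zero. For at $\varphi_{0}+\varepsilon\varphi_{1}$, its lowest term in $\varepsilon$ is a non-zero multiple of the polynomial of Lemma \ref{lem:generic}(2), evaluated at the components of $\varphi_{1}$ at $Q$.

Let $\varphi \in \mathcal{X}$ be a point where this regulator is non-zero. The same then holds for every field $M'$ between $F$ and $M$. Write $\theta(T)$ and $z(T)$ for $\theta_{\tilde{S}}(\varphi;T)$ and $z_{\tilde{S}}(\varphi;T)$. By the Artin formalism, \eqref{eq:cnf} and Proposition \ref{prop:z}(3), the product of $\psi(\theta(T))/\psi(z(T))$ over the characters $\psi$ of $\Gal(M'/F)$ takes the value $u(1_{M'})=\prod_{\psi} u(\psi)$ at $T=0$. By M\"obius inversion, the product over the $\chi'$ takes the value $\prod u(\chi')$. By property (2), this gives the required identity for $\tilde{Q}$ at the point $\varphi$. Such points are Zariski dense.
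\end{proof}

\subsection{Unique factorisation}

\begin{theorem}\label{thm:match}
For each regular $\chi$ there is $\tu(\chi) \in (\C_{p}')^{\times}$ such that $\theta_{Q}(\chi)=\tu(\chi)z_{Q}(\chi)$ for all $Q$.
\end{theorem}

\begin{proof}
\emph{Step 1.} Let $Q$ be as in Lemma \ref{lem:generic}(1), with common variable $t_{q}$. Each $\theta_{Q}(\chi')$ has degree at most one in $t_{q}$. So Proposition \ref{prop:norm} and unique factorisation give
\[
\theta_{Q}(\chi)=\tu(\chi)z_{Q}(\chi^{*})
\]
for a unique conjugate $\chi^{*}$ of $\chi$ and a unique non-zero constant $\tu(\chi)$. This identity passes to subsets of $Q$, and any two sets are contained in a set as in Lemma \ref{lem:generic}(1). Hence it holds for all $Q$, with the same $\chi^{*}$ and $\tu(\chi)$. We must show that $\chi^{*}=\chi$.

\emph{Step 2.} Let $F'/F$ be abelian and $p$-unramified, and suppose that $\chi|_{F'}$ is regular. Write $(\chi|_{F'})^{*}=\chi^{a}|_{F'}$. By Lemma \ref{lem:artin}, $\theta_{Q}(\chi)$ divides $\theta_{Q}(\chi|_{F'})$, which is a constant times $\prod_{\eta}z_{Q}(\chi^{a}\eta)$, the product being over the characters of $\Gal(F'/F)$. By Lemma \ref{lem:generic}(1), $\chi^{*}=\chi^{a}\eta$ for some $\eta$. Thus $\chi^{*}|_{F'}=(\chi|_{F'})^{*}$.

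Let $\chi$ have order $d$. Let $\chi_{1}$ be a character of $G_{\Q}$ of order $d$ whose conductor is a large prime, and let $F'/F$ be cut out by $\chi_{1}\chi^{-1}$. Then $\chi|_{F'}=\chi_{1}|_{F'}$ is regular of order $d$. It follows that $\chi^{*}=\chi^{a_{F}}$, where $a_{F} \in (\Z/d)^{\times}$ depends only on $F$ and $d$. Moreover, $a_{F}$ is unchanged in abelian $p$-unramified extensions.

\emph{Step 3.} We show that $a_{k}=1$. Let $\bar{\lambda}$ be defined like $\lambda_{1}$, but using the complex conjugate embedding. Put $\bar{\theta}_{S}=E\bar{\lambda}(\epsilon_{S})$ and $\bar{z}_{S}=u^{-1}\bar{\theta}_{S}$. Both have bounded denominators and expansions as in Proposition \ref{prop:z}(2). For $\bar{z}$ the proof is the same. For $\bar{\theta}$, pair the cycles of \S \ref{subsec:cycles} with the distribution on $\cS_{0}$ given by the $p$-adic logarithms of the conjugated values of $\Theta$.

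By \eqref{eq:klf} we have $\theta_{S}\bar{z}_{S}=z_{S}\bar{\theta}_{S}$, and so $\theta_{Q}(\chi)\bar{z}_{Q}(\chi)=z_{Q}(\chi)\bar{\theta}_{Q}(\chi)$. On the $\chi$-part, the entries $\lambda_{1}(\pi)$ and $\bar{\lambda}(\pi)$ in \eqref{eq:border} can be varied independently. So the proof of Lemma \ref{lem:generic}(1) also allows us to assume that $z_{Q}(\chi)$ does not divide $\bar{z}_{Q}(\chi)$. It then divides $\theta_{Q}(\chi)$, as required.

\emph{Step 4.} Put $f(F)=1$ if $a_{F}=1$, and $f(F)=0$ otherwise. We claim that
\begin{equation}\label{eq:brauer}
\sum n_{i}\,\ind\,1_{F_{i}}=0 \text{ in } R_{G_{k}} \quad \Longrightarrow \quad \sum n_{i}f(F_{i})=0.
\end{equation}
Let $M/k$ be a Galois extension containing the $F_{i}$, and take $\chi_{1}$ as above with conductor unramified in $M$. Choose $Q$ so that $z_{Q}(\rho\chi_{1}^{a})$ is non-constant for all $a \in (\Z/d)^{\times}$ and all irreducible characters $\rho$ of $\Gal(M/k)$. Add a prime $q$ for which the block $R$ in \eqref{eq:border} vanishes when $\rho \neq 1$, and $(R,C)$ is generic when $\rho=1$.

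For $\rho \neq 1$, the polynomial $z_{Q \cup \{q\}}(\rho\chi_{1}^{a})$ is then $z_{Q}(\rho\chi_{1}^{a})$ times a polynomial in $t_{q}$ alone. The polynomials $z_{Q \cup \{q\}}(\chi_{1}^{a})$ are irreducible and non-proportional, and each involves $t_{q}$ and another variable. Hence $z_{Q \cup \{q\}}(\chi_{1})$ divides $\theta_{Q \cup \{q\}}(\chi_{1}|_{F_{i}})$ exactly $f(F_{i})$ times, and \eqref{eq:brauer} follows from Lemma \ref{lem:artin}.

Let $F'/F$ be cyclic of prime degree $l$. Choose a different cyclic extension $F_{0}/F$ of degree $l$ that is $p$-unramified. By Step 2, $f(F_{0})=f(F)$, and $f$ takes the value $f(F')$ on $F'F_{0}$ and on its other $l$ subfields of degree $l$ over $F$. The Brauer relation in $C_{l} \times C_{l}$ gives $f(F')+lf(F)=f(F)+lf(F')$. So $f$ is unchanged in all cyclic extensions.

Finally, let $M/k$ be Galois and $H \subseteq \Gal(M/k)$. By Artin's induction theorem, $|H| \cdot 1_{H}=\sum_{C} n_{C}\,\ind_{C}^{H}1$ with $C$ cyclic and $\sum n_{C}=|H|$. By \eqref{eq:brauer}, $f(M^{H})=f(M)$. Thus $f$ is constant, and it equals $1$ by Step 3.
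\end{proof}

\subsection{Units of Iwasawa algebras}
We now take a second limit. By Lemma \ref{lem:cheb}(1) we can fix Dirichlet characters $\varphi$ and $\varphi'$, of conductors $\ell$ and $\ell'$, with $\varphi(\ell') \neq 0$ and $\varphi'(\ell) \neq 0$. Call a patched character \emph{admissible} if each of its ramified primes $v$ either divides $\ell\ell'$ or satisfies $\varphi(v) \neq 0$.

Consider a finite set of admissible characters of $F$ that contains $\varphi$ and $\varphi'$. Modulo $p^{a}$, it cuts out a sequence of extensions whose Galois groups are the same for almost all $m$. The inverse limit over $a$ is a group $\Z_{p}^{d}$. Let $\cA_{F}$ be the inverse limit of these groups over all such finite sets; it is torsion-free. A character $\chi$ of $\cA_{F}$ of finite order is a sequence $(\chi_{m})$ of characters of $G_{F}$.

\begin{theorem}\label{thm:units}
For each $F$ and each $p$-unramified linear character $\eta$ of $G_{F}$ there is an element $\tu_{\eta}$, equal to a non-zero constant times a unit of $W''[\eta][[\cA_{F}]]$, such that:
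\begin{enumerate}
\item $\tu_{1_{F}}(1)=u(1_{F})$;
\item if $\sum n_{i}\,\ind(\eta_{i}\chi_{i,m})=0$ in $R_{G_{k}}$ for almost all $m$, where $\chi_{i}$ is a character of $\cA_{F_{i}}$, then $\prod\tu_{\eta_{i}}(\chi_{i})^{n_{i}}=1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a quotient $\Z_{p}^{d}$ as above and put $\Lambda=W''[\eta][[\Z_{p}^{d}]]$. Let $S_{1}$ be the set of auxiliary primes with non-trivial inertia group in $\Z_{p}^{d}$. By admissibility, their decomposition groups $D_{v}$ have rank two. Let $D_{0}$ be the group generated by the inertia groups above $\ell\ell'$, which has rank at least two. With $b$ the order of $\eta$, the ideal
\[
\fj=I(D_{0})\prod_{v \in S_{1}}I(D_{v}^{b})
\]
of $\Lambda$ has height at least two. If $\chi$ is non-trivial on $D_{0}$, then $\eta\chi_{m}$ is regular.

Apply Lemma \ref{lem:fitting} to the field cut out by $\eta$ and by our characters modulo $p^{a}$, with $S$ the union of $S_{1}$ and the primes ramified in $\eta$. The constant $c$ does not depend on $a$ or $m$. After twisting by $\eta$, the ideal $I(G_{v})$ at a prime ramified in $\eta$ contains a fixed non-zero constant. So for $x \in \fj^{c}$, a bounded multiple of $x$ is an integral combination of coefficients of the $z_{S,Q}$. By Theorem \ref{thm:match}, the same combination of coefficients of the $\theta_{S,Q}$ is, at regular characters, that multiple of $x\tu$.

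It follows that for $x \in \fj^{c+1}$, the function $\chi \mapsto \lim\chi(x)\tu(\eta\chi_{m})$ is a bounded measure. By property (1) of $\theta$ and $z$, it lies in $\alpha'\Lambda[1/p]$ for some $\alpha' \in \C_{p}^{\times}$. As $\Lambda$ is regular and $\fj$ has height at least two, there is $\tu_{\eta} \in \alpha'\Lambda[1/p]$ with
\begin{equation}\label{eq:interp}
\tu_{\eta}(\chi)=\lim\tu(\eta\chi_{m}) \quad \text{whenever } \chi(\fj) \neq 0.
\end{equation}
Any character satisfies $\chi(\fj) \neq 0$ after it is twisted by a character of large order factoring through $\varphi$. So these elements are compatible as $\Z_{p}^{d}$ varies.

By Proposition \ref{prop:norm} and \eqref{eq:acnf}, the product of $\tu$ over the $\Q$-conjugates of a regular character is a unit. Conjugates over $W[\eta]$ give values of the same valuation. Hence a product of finitely many of the power series $\chi \mapsto \tu_{\eta^{s}}(\chi^{s})$, including the one with $s=1$, has valuation zero at all $\chi$ with $\chi(\fj) \neq 0$. Scale this product so that it lies in $\Lambda$ and is non-zero modulo the uniformiser. Restrict it to a one-parameter group of characters on which this remains true and $\fj$ does not vanish. The Weierstrass preparation theorem shows that its constant term is a unit. So $\tu_{\eta}$ is a constant times a unit.

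To prove (2), twist the relation by a character of large order factoring through $\varphi$. Then Lemma \ref{lem:artin} applies, with $\sigma$ in an inertia group at $\ell$. By Lemma \ref{lem:generic}(1) and the Artin formalism for $z_{Q}$, the twisted relation holds for $\tu$. We obtain an identity between power series in one variable at infinitely many points, and hence everywhere.

To prove (1), let $S=\{v \mid \ell\}$. For each $m$, choose auxiliary primes $Q$ that split in the field cut out by the $m$-th term of $\varphi$. The constant in Lemma \ref{lem:cheb}(3) depends on neither $H$ nor the precision. So the proof of Lemma \ref{lem:generic}(2) allows us to do this with $|Q|$ bounded, and in such a way that the iterated limit of $\Reg_{S,Q}(\varphi)$ is non-zero. Let $\theta(T)$ and $z(T)$ be the limits of $\theta_{S,Q}$ and $z_{S,Q}$. By \eqref{eq:interp}, $\theta(T)$ is the product of $z(T)$ and the restriction of $\tu_{1_{F}}$ to the characters factoring through $\varphi$. Comparing the coefficients of $T^{|S|-1}$, using \eqref{eq:cnf} and Proposition \ref{prop:z}(3), gives (1).
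\end{proof}

\section{New cases of the ETNC}\label{sec:results}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $L/K$ be a finite Galois extension of number fields with Galois group $G$, where $K$ contains an imaginary quadratic field $k$. Suppose that every character of $G$ is a $\Z$-linear combination of permutation characters. Let $p$ be a prime such that $L/K$ is $p$-unramified and $p$ divides no ramification index of $L/K$. If $p=2$, suppose also that $2$ is unramified in $k$ and that $\sqrt{-1} \in K$. Then $\ETNC_{p}(L/K)$ holds.
\end{theorem}

\begin{proof}
By \eqref{eq:acnf}, $u$ maps $R_{G}$ into $\Z_{p}^{\times}$, so it represents a torsion element of $K_{0}(\Z_{p}[G],\Q_{p})$. By a result of Gruenberg, Ritter and Weiss \cite[Proposition 9]{GRW}, such an element vanishes if its image vanishes for every subquotient $C \times P$ of $G$, where $C$ is cyclic of order prime to $p$ and $P$ is a $p$-group. Write $C \times P=\Gal(L'/F)$ and $M=(L')^{C}$. Then $M/F$ is unramified with group $P$. For each character $\eta$ of $C$, we must show that $\rho \mapsto u(\eta\rho)$ lies in $\Det(\Z_{p}[\eta][P]^{\times})$.

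The set of admissible characters of $M$ is stable under $P$. So the Galois groups over $F$ of the fields defining $\cA_{M}$ have an inverse limit $\cG$, which is an extension of $P$ by $A=\cA_{M}$. Let $A \subseteq H \subseteq \cG$, and let $F_{H}$ be the corresponding subfield of $M$. Admissible characters of $F_{H}$ factor through $H$. Conversely, since $M/F$ is unramified, a linear character of $H$ of finite order is ramified only at auxiliary primes. By Lemma \ref{lem:cheb}(4) it lifts to a patched character of $F_{H}$, and by the last assertion of that lemma the lift can be taken to be admissible. Hence $H^{\ab}=\cA_{F_{H}}$, and \eqref{eq:tf} holds.

Let $x_{H}$ be the element $\tu_{\eta}$ for the field $F_{H}$. By Theorem \ref{thm:units}(2) there is a homomorphism $f$ on $R_{\cG}$ with $f(\ind_{H}^{\cG}\chi)=\chi(x_{H})$. Let $\chi$ be a linear character of $H/A$. By hypothesis, the character of $G$ induced from $\eta\chi$ has the form $\sum n_{i}\,\ind\,1_{F_{i}}$. So both parts of Theorem \ref{thm:units} together give
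\[
\chi(x_{H})=\prod_{i}\tu_{1_{F_{i}}}(1)^{n_{i}}=\prod_{i}u(1_{F_{i}})^{n_{i}}=u(\eta\chi) \in \Z_{p}^{\times}.
\]
Taking $\chi=1$ shows that $x_{H}$ is a unit of $W''[[H^{\ab}]]$. Letting $H$ and $\chi$ vary shows that $f(\rho)=u(\eta\rho)$ for all $\rho \in R_{P}$. The result now follows from Proposition \ref{prop:glue}, with $\cO'=W''$ and $\cO_{0}=\Z_{p}[\eta]$.
\end{proof}

\begin{remark}
By Young's rule, the hypothesis on $G$ holds for all symmetric groups. It is preserved under direct products and quotients.
\end{remark}

\begin{theorem}\label{thm:full}
Let $L/K$ be an unramified Galois extension of number fields whose Galois group is a product of symmetric groups. If $\Q(\zeta_{12}) \subseteq K$, then $\ETNC(L/K)$ holds.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:main} for every $p$, with $k=\Q(\sqrt{-3})$.
\end{proof}

\begin{corollary}\label{cor:every}
For every finite group $G$ there are infinitely many Galois extensions of number fields $L/F$ with $\Gal(L/F) \simeq G$ such that $\ETNC(L/F)$ holds.
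\end{corollary}

\begin{proof}
Embed $G$ in $S_{n}$, and let $L_{0}$ be an $S_{n}$-extension of $K_{0}=\Q(\zeta_{12})$. By Krasner's lemma and weak approximation, there are infinitely many extensions $K/K_{0}$, linearly disjoint from $L_{0}$, whose completions above each prime ramified in $L_{0}$ contain the corresponding completion of $L_{0}$. Then $L=L_{0}K$ is an unramified $S_{n}$-extension of $K$. Apply Theorem \ref{thm:full} and restrict to $F=L^{G}$.
\end{proof}

\begin{corollary}
Let $K$ contain an imaginary quadratic field. Let $F/K$ be an extension of degree $n$ whose Galois closure $L/K$ has group $S_{n}$. If the discriminant of $F/K$ is squarefree and prime to $n!$, then $\ETNC(L/K)$ holds outside its $2$-part.
\end{corollary}

\begin{proof}
The non-trivial inertia groups are generated by transpositions, so Theorem \ref{thm:main} applies to all odd $p \leq n$. For $p>n$ the order $\Z_{p}[S_{n}]$ is maximal, and \eqref{eq:acnf} suffices.
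\end{proof}

\subsection{Other conjectures}

\begin{corollary}
For the extensions of Theorem \ref{thm:full} and those constructed in the proof of Corollary \ref{cor:every}, the following hold:
\begin{enumerate}
\item the Lifted Root Number Conjecture and Chinburg's $\Omega(3)$-conjecture;
\item Burns' conjecture on the annihilation of class groups, as stated in \cite[\S 7]{JN};
\item the Rubin--Stark conjecture for every abelian intermediate extension;
\item the leading term conjecture at $s=1$ of Breuning and Burns.
\end{enumerate}
\end{corollary}

\begin{proof}
For the implications from the ETNC to (1), (2) and (3), see \cite[\S 5]{JN} together with \cite{GRW}, then \cite[\S 7]{JN}, and then \cite{BKS}. The extensions are unramified, so the global epsilon constant conjecture holds for them \cite{BlB}. Hence (4) follows from \cite[Theorem 5.2]{BrB}.
\end{proof}

\begin{thebibliography}{BBDS}

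\bibitem[Bl]{Bl} W. Bley, \emph{Equivariant Tamagawa number conjecture for abelian extensions of a quadratic imaginary field}, Doc. Math. \textbf{11} (2006).

\bibitem[BlB]{BlB} W. Bley and D. Burns, \emph{Equivariant epsilon constants, discriminants and \'etale cohomology}, Proc. London Math. Soc. \textbf{87} (2003).

\bibitem[BrB]{BrB} M. Breuning and D. Burns, \emph{Leading terms of Artin $L$-functions at $s=0$ and $s=1$}, Compos. Math. \textbf{143} (2007).

\bibitem[Br]{Br} A. Brumer, \emph{On the units of algebraic number fields}, Mathematika \textbf{14} (1967).

\bibitem[BBDS]{BBDS} D. Bullach, D. Burns, A. Daoud and S. Seo, \emph{Dirichlet $L$-series at $s=0$ and the scarcity of Euler systems}, arXiv:2111.14689.

\bibitem[BH]{BH} D. Bullach and M. Hofer, \emph{The equivariant Tamagawa number conjecture for abelian extensions of imaginary quadratic fields}, Doc. Math. \textbf{28} (2023).

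\bibitem[BF1]{BF1} D. Burns and M. Flach, \emph{Tamagawa numbers for motives with (non-commutative) coefficients}, Doc. Math. \textbf{6} (2001).

\bibitem[BF2]{BF2} D. Burns and M. Flach, \emph{Tamagawa numbers for motives with (noncommutative) coefficients II}, Amer. J. Math. \textbf{125} (2003).

\bibitem[BG]{BG} D. Burns and C. Greither, \emph{On the equivariant Tamagawa number conjecture for Tate motives}, Invent. Math. \textbf{153} (2003).

\bibitem[BKS]{BKS} D. Burns, M. Kurihara and T. Sano, \emph{On zeta elements for $\mathbb{G}_{m}$}, Doc. Math. \textbf{21} (2016).

\bibitem[CPT]{CPT} T. Chinburg, G. Pappas and M. J. Taylor, \emph{$K_{1}$ of a $p$-adic group ring I. The determinantal image}, J. Algebra \textbf{326} (2011).

\bibitem[CW]{CW} J. Coates and A. Wiles, \emph{Kummer's criterion for Hurwitz numbers}, Algebraic number theory (Kyoto, 1976), Tokyo, 1977.

\bibitem[Co]{Co} P. Colmez, \emph{R\'esidu en $s=1$ des fonctions z\^eta $p$-adiques}, Invent. Math. \textbf{91} (1988).

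\bibitem[CS]{CS} P. Colmez and L. Schneps, \emph{$p$-adic interpolation of special values of Hecke $L$-functions}, Compos. Math. \textbf{82} (1992).

\bibitem[DKS]{DKS} S. Dasgupta, M. Kakde and J. Silliman, \emph{On the equivariant Tamagawa number conjecture}, arXiv:2312.09849.

\bibitem[DS]{DS} S. Dasgupta and M. Spie{\ss}, \emph{Partial zeta values, Gross's tower of fields conjecture, and Gross--Stark units}, J. Eur. Math. Soc. \textbf{20} (2018).

\bibitem[Fl]{Fl} M. Flach, \emph{On the cyclotomic main conjecture for the prime $2$}, J. Reine Angew. Math. \textbf{661} (2011).

\bibitem[Gr]{Gr} B. H. Gross, \emph{On the values of abelian $L$-functions at $s=0$}, J. Fac. Sci. Univ. Tokyo \textbf{35} (1988).

\bibitem[GRW]{GRW} K. W. Gruenberg, J. Ritter and A. Weiss, \emph{A local approach to Chinburg's root number conjecture}, Proc. London Math. Soc. \textbf{79} (1999).

\bibitem[Hi]{Hi} M. Hirose, \emph{Shintani zeta functions and a refinement of Gross's leading term conjecture}, preprint, 2016.

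\bibitem[JN]{JN} H. Johnston and A. Nickel, \emph{On the equivariant Tamagawa number conjecture for Tate motives and unconditional annihilation results}, Trans. Amer. Math. Soc. \textbf{368} (2016).

\bibitem[JN2]{JN2} H. Johnston and A. Nickel, \emph{On the $p$-adic Stark conjecture at $s=1$ and applications}, J. London Math. Soc. \textbf{101} (2020).

\bibitem[Ka]{Ka} M. Kakde, \emph{The main conjecture of Iwasawa theory for totally real fields}, Invent. Math. \textbf{193} (2013).

\bibitem[Kat]{Kat} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque \textbf{295} (2004).

\bibitem[KS1]{KS1} G. Kings and J. Sprang, \emph{Eisenstein--Kronecker classes, integrality of critical values of Hecke $L$-functions and $p$-adic interpolation}, Ann. of Math. \textbf{202} (2025).

\bibitem[KS2]{KS2} G. Kings and J. Sprang, \emph{$p$-adic $L$-functions for Hecke characters of totally imaginary fields}, arXiv:2603.15446.

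\bibitem[RW]{RW} J. Ritter and A. Weiss, \emph{On the ``main conjecture'' of equivariant Iwasawa theory}, J. Amer. Math. Soc. \textbf{24} (2011).

\bibitem[Ru]{Ru} K. Rubin, \emph{Global units and ideal class groups}, Invent. Math. \textbf{89} (1987).

\bibitem[Sc]{Sc} A. Schinzel, \emph{Abelian binomials, power residues and exponential congruences}, Acta Arith. \textbf{32} (1977).

\bibitem[ST]{ST} P. Schneider and J. Teitelbaum, \emph{$p$-adic Fourier theory}, Doc. Math. \textbf{6} (2001).

\bibitem[Sw]{Sw} N. Sweeting, \emph{Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, preprint, 2020.

\bibitem[Ta]{Ta} M. J. Taylor, \emph{Classgroups of group rings}, London Math. Soc. Lecture Note Ser. \textbf{91}, Cambridge, 1984.

\end{thebibliography}

\end{document}
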